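\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\BB}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\sg}{\mathsf s}
\newcommand{\kn}{\mathsf k}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The Nagaoka Polaron: Energy Asymptotics and Fluctuation Estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Nagaoka's theorem, one hole turns the Hubbard model with infinite repulsion into a saturated ferromagnet. At finite repulsion and in large volume, the hole has long been expected to polarize only a ball around itself, called the Nagaoka polaron. We prove this for the $t$-$J$ model in every dimension $d\geq2$, uniformly in the volume. We determine the energy of the hole as $J\to0$ with the sharp constant, and show that in every state of almost minimal energy the polarized region is close to a ball and has almost maximal spin. We prove the same energy asymptotics for the Hubbard model and deduce that, in dimensions two and three, two holes bind at large repulsion. The proof combines a discrete-to-continuum extension, the sharp quantitative Faber--Krahn inequality, and a quantitative form of Nagaoka's theorem.
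\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Several problems in mathematical physics lead to a competition between the kinetic energy of a confined particle and the cost of the region that confines it. If this cost is $\nu$ per unit volume, one has to minimize
\begin{equation}\label{intro:FK}
\lambda_1(\Omega)+\nu|\Omega|
\end{equation}
over open sets $\Omega\subset\Rd$, where $\lambda_1$ is the first Dirichlet eigenvalue of the Laplacian. By the Faber--Krahn inequality the minimizers are balls, and by its quantitative form \cite{BDV} almost minimizers are close to balls.

It is much less clear that \eqref{intro:FK} is the right problem when the medium is a quantum many-body system which the particle rearranges as it moves. We study the standard example, a hole in an antiferromagnet. On a torus $\Lambda=(\Z/M\Z)^d$, with $d\geq2$ and $M$ even, the $t$-$J$ Hamiltonian with unit hopping is
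\begin{equation}\label{intro:tJ}
-\sum_{x\sim y}\sum_{\sigma=\uparrow,\downarrow}\mathcal P\big(c^*_{x\sigma}c_{y\sigma}+c^*_{y\sigma}c_{x\sigma}\big)\mathcal P+J\sum_{x\sim y}\Big(\mathbf S_x\cdot\mathbf S_y-\frac{n_xn_y}4\Big)\,,
\end{equation}
where $\mathcal P$ excludes doubly occupied sites. Let $e_\Lambda(J)$ be its ground state energy with $\#\Lambda-1$ electrons minus its ground state energy with $\#\Lambda$ electrons. For $J=0$ the theorem of Thouless and Nagaoka \cite{Tho,Nag,Tas} says that the ground state with one hole is fully polarized, and $e_\Lambda(0)=-2d$. For $J>0$, polarizing the spins costs $\kappa J$ per site, where $-\kappa J$ is the ground state energy per site of the undoped model. One therefore expects that, for small $J$, the hole lives in a ferromagnetic ball which minimizes \eqref{intro:FK} with $\nu=\kappa J$. Its radius is
\begin{equation}\label{intro:R}
R=\Big(\frac{2\lambda_1(B_1)}{d\,|B_1|\,\kappa J}\Big)^{\frac1{d+2}}\,.
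\end{equation}

This object is the \emph{Nagaoka polaron}. The picture goes back to work on magnetic semiconductors and insulators \cite{Nagaev,BR}, and underlies the theory of phase separation in \cite{EKL}. White and Affleck \cite{WA} describe it as widely believed, state the predicted energy, radius and spin in their formulas (6) and (7), and test them numerically. We refer to \cite{Mas} for further computations, including two holes, and to \cite{Leb} for a related experiment. The ferromagnetic ball is a trial state, so it gives an upper bound on $e_\Lambda(J)$. In the other direction we know of no volume-independent bound better than the trivial one, $e_\Lambda(J)\geq-2d$, and of no proof that a polarized region forms. The closest rigorous results known to us concern $J=0$ \cite{Tas,AL} or a classical background \cite{FLU}.

Our aim is to prove the prediction. The simplest consequence of the main theorem is that, as $J\to0$ and uniformly in $M\geq R^2$,
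\begin{equation}\label{intro:energy}
e_\Lambda(J)=-2d+\frac{d+2}{d}\,\frac{\lambda_1(B_1)}{R^2}\big(1+O(\delta)\big)\,,\qquad \delta=R^{-\frac2{d+9}}\,.
\end{equation}
For $d=2$ this reads $e_\Lambda(J)=-4+2j_0\sqrt{\pi\kappa J}+O(J^{6/11})$, where $j_0$ is the first zero of the Bessel function of order zero. With the numerical value $\kappa\approx1.17$, this is the formula $-4+9.2\sqrt J$ of \cite{WA}.

Theorem~\ref{thm:main} also describes the states. Divide $\Lambda$ into mesoscopic blocks, and measure the position of the hole and the total spin of each block. Let $\cD$ be the union of the almost fully polarized blocks in a window around the hole which is much larger than $R$. In any state whose energy is within $\alpha R^{-2}$ of the minimum, $\alpha\le1$, we have
\begin{equation}\label{intro:fluct}
\Big\langle\min_{z\in\Lambda}\#\big(\cD\,\Delta\,(B_R(z)\cap\Lambda)\big)\Big\rangle\leq CR^d(\alpha+\delta)^{\frac12}\,.
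\end{equation}
Moreover, the total spin of $\cD$ is $\frac12|B_R|(1+o(1))$ as $\alpha,J\to0$. Thus the polarization does not rotate across the polaron.

In Theorem~\ref{thm:hubbard} we prove the analogue of \eqref{intro:energy} for the Hubbard model with repulsion $U=4/J$, again uniformly in the volume. If $E_k$ is the ground state energy with $k$ holes, we obtain on the square lattice
\[
E_1+E_{-1}-2E_0=U-8+8j_0\sqrt{\pi\kappa/U}+O(U^{-6/11})\,,\qquad 2E_1-E_0-E_2\geq c\,U^{-1/2}\,.
\]
The first formula should be compared with the value $U-4+O(U^{-1})$ in one dimension \cite{LW}. The second says that two holes have positive binding energy, although the interaction is purely repulsive. This effect is well known on small clusters, see \cite[Section~3]{ABKR}.

Our starting point is the method used by Cicalese, Kreutz and Mansoor \cite{CKM} for the discrete isocapacitary problem, which builds on \cite{CL,CKLM}. A lattice function is interpolated on the Kuhn triangulation, which preserves its Dirichlet energy exactly. A sharp quantitative inequality in the continuum then turns an energy bound into a fluctuation estimate. In our problem no set is given, and two further ingredients are needed to produce one. The first is a quantitative Nagaoka theorem, which shows that a hole of low kinetic energy avoids unpolarized blocks. The second is a localization in the block spins, which fixes the set of polarized blocks at negligible cost. For the Hubbard model we add a loop expansion that separates the doped hole from virtual charge fluctuations.

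We do not expect our error exponents to be optimal. The statements on shape and spin are proved for the $t$-$J$ model only, and nothing is claimed about a positive density of holes.

Section~\ref{sec:notation} fixes the notation and contains the discrete-to-continuum step. Section~\ref{sec:model} describes the one-hole problem and proves the quantitative Nagaoka theorem. The main theorem is stated and proved in Section~\ref{sec:fluct}, and Section~\ref{sec:hubbard} treats the Hubbard model.

\section{Notation and Preliminaries}\label{sec:notation}

The letters $C,c$ denote positive constants which depend only on $d$ and may change at each occurrence. We write $B_r(z)$ for the open Euclidean ball and $\BB_r(z)=B_r(z)\cap\Zd$, and omit $z$ when $z=0$. The Dirichlet eigenvalues of $\Omega\subset\Rd$ are $\lambda_j(\Omega)$, and we set $\lambda=\lambda_1(B_1)$ and $\omega=|B_1|$. A sum over $x\sim y$ counts each nearest-neighbour edge once. Subsets of $\Lambda$ of diameter less than $M/4$ are identified with subsets of $\Zd$. For an operator $O$ we write $\langle O\rangle_\psi=\langle\psi,O\psi\rangle$.

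\subsection{Kuhn decomposition}
For a finitely supported $u\colon\Zd\to\mathbb R$ let
\[
D(u)=\sum_{x\sim y}|u(x)-u(y)|^2\,.
\]
The Kuhn decomposition consists of the integer translates of the $d!$ simplices $\{0\leq x_{\pi(d)}\leq\dots\leq x_{\pi(1)}\leq1\}$, where $\pi$ is a permutation. Let $\hat u$ be the interpolation of $u$ which is affine on each simplex, and let $\bar u$ equal $u(x)$ on $x+[0,1)^d$. Then
\begin{equation}\label{eq:kuhn}
\int_{\Rd}|\nabla\hat u|^2=D(u)\,,\qquad\int_{\Rd}|\hat u-\bar u|^2\leq CD(u)\,.
\end{equation}
The identity, taken from \cite{CKLM,CKM}, holds because each simplex has one edge in each coordinate direction, and each lattice edge lies in $d!$ simplices of volume $1/d!$. The inequality holds because, on each unit cube, $|\hat u-\bar u|$ is at most the oscillation of $u$ on the vertices.

Let $\mu_j(A)$ be the eigenvalues of the form $D$ on functions supported in $A$. For large $r$,
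\begin{equation}\label{eq:mu}
\mu_j(\BB_r)\leq\lambda_j(B_1)r^{-2}+Cr^{-3}\,,\qquad j=1,2\,.
\end{equation}
Indeed, for $\phi\in H^1_0(B_{r-\sqrt d})$ put $u(x)=\int_{x+[0,1)^d}\phi$. Jensen's inequality gives $D(u)\leq\int|\nabla\phi|^2$, and Poincar\'e's inequality gives $\sum u^2\geq\int\phi^2-C\int|\nabla\phi|^2$. Now apply the min-max principle.

\subsection{A Faber--Krahn inequality with soft walls}
We use the following result of Brasco, De Philippis and Velichkov.

\begin{theorem}[\cite{BDV}]\label{thm:BDV}
If $\Omega\subset\Rd$ is open and $|\Omega|=|B_r|$, then
\[
r^2\lambda_1(\Omega)-\lambda\geq c\inf_{z\in\Rd}\Big(\frac{|\Omega\Delta B_r(z)|}{|\Omega|}\Big)^2\,.
\]
\end{theorem}

For $R>0$ set
\[
\nu_R=\frac{2\lambda}{d\omega}R^{-d-2}\,,\qquad m_R=\min_{r>0}\big(\lambda r^{-2}+\nu_R\,\omega r^d\big)=\frac{d+2}d\,\lambda R^{-2}\,.
\]
The minimum is attained at $r=R$, and the function being minimized has second derivative at least $cR^{-4}$.

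In the next lemma the function need not vanish outside the set. Truncations of this kind are familiar from the study of random walks among obstacles, see \cite{BC,DFSX}.

\begin{lemma}\label{lem:FK}
Fix $C_0>0$. Let $\delta$ be small enough and $R^{-2}\leq\delta^3$. Let $Z\subset\Zd$ be finite and let $u\geq0$ be finitely supported, with
\[
\sum_xu(x)^2=1\,,\qquad\sum_{x\notin Z}u(x)^2\leq C_0\delta^3\,,\qquad D(u)+\nu_R\#Z\leq2m_R\,.
\]
Then the following hold, with constants that may depend on $C_0$.
\begin{itemize}
\item[(1)] $D(u)+\nu_R\#Z\geq m_R-C\delta R^{-2}$.
\item[(2)] If $D(u)+\nu_R\#Z\leq m_R+\eta R^{-2}$ with $\delta\leq\eta\leq1$, then $\#(Z\Delta\BB_R(z))\leq C\eta^{1/2}R^d$ for some $z\in\Zd$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $D(u)\leq CR^{-2}$ and $\#Z\leq CR^d$. Let $\bar Z=Z+[0,1)^d$. By \eqref{eq:kuhn}, $\|\hat u\|_2\geq1-C\delta$ and $\int_{\Rd\setminus\bar Z}\hat u^2\leq C\delta^3$. Put $h=\delta R^{-d/2}$, $\Omega=\{\hat u>h\}$ and $v=(\hat u-h)_+\in H^1_0(\Omega)$. Then
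\[
|\Omega\setminus\bar Z|\leq C\delta^3h^{-2}=C\delta R^d\,,\qquad\|\hat u-v\|_2^2\leq h^2\#Z+C\delta^3\leq C\delta^2\,.
\]
Hence $\|v\|_2\geq1-C\delta$, and \eqref{eq:kuhn} gives $\lambda_1(\Omega)\leq D(u)+C\delta R^{-2}$. Define $r$ by $|\Omega|=\omega r^d$. Since $|\Omega|+|\Omega\Delta\bar Z|=\#Z+2|\Omega\setminus\bar Z|$, we obtain
\[
\big[\lambda_1(\Omega)-\lambda r^{-2}\big]+\big[\lambda r^{-2}+\nu_R\,\omega r^d-m_R\big]+\nu_R|\Omega\Delta\bar Z|\leq D(u)+\nu_R\#Z-m_R+C\delta R^{-2}\,.
\]
The three terms on the left are nonnegative, which proves (1).

Under the assumption of (2), each term is at most $C\eta R^{-2}$. The second gives $|r-R|\leq C\eta^{1/2}R$. The first and Theorem~\ref{thm:BDV} then give $|\Omega\Delta B_R(z)|\leq C\eta^{1/2}R^d$ for some $z\in\Rd$. The third gives $|\Omega\Delta\bar Z|\leq C\eta R^d$. Rounding $z$ and passing to lattice points produces an error of at most $CR^{d-1}\leq C\eta^{1/2}R^d$.
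\end{proof}

\section{One hole in the $t$-$J$ model}\label{sec:model}

Attach to each site the space $\mathbb C^3$, spanned by the two spin states and by the hole. Let $\cH=\bigoplus_{x\in\Lambda}\cH_x$ be the subspace of $(\mathbb C^3)^{\otimes\Lambda}$ with exactly one hole, where $\cH_x$ corresponds to a hole at $x$. We write $\psi=(\psi_x)_x$ and denote by $X$ the position of the hole.

Let $\tau_{xy}$ exchange the factors $x$ and $y$. Let $\sg_{xy}=\frac14n_xn_y-\mathbf S_x\cdot\mathbf S_y$ be the projection onto the spin singlet of $x$ and $y$; it vanishes if the hole is at $x$ or $y$. For $A\subset\Lambda$ set
\[
W_A=\sum_{x\sim y,\ x,y\in A}\sg_{xy}\,,\qquad h_A=-\sum_{x\sim y,\ x,y\in A}\tau_{xy}\one_{\{X\in\{x,y\}\}}-JW_A\,,
\]
where $h_A$ acts on the one-hole space of $A$. This is the Hamiltonian \eqref{intro:tJ} on $A$ with one hole. As in \cite{Tas}, the fermionic signs disappear in the basis $(-1)^{x_1+\dots+x_d}c_{x\uparrow}\prod_yc^*_{y\sigma_y}|0\rangle$, where $\sigma_x={\uparrow}$ and the product is taken in a fixed order.

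Let $w(A)$ be the largest eigenvalue of $W_A$ on $(\mathbb C^2)^{\otimes A}$. The undoped ground state energy is $-Jw(\Lambda)$. Define
\[
K(\psi)=\sum_{x\sim y}\|\psi_y-\tau_{xy}\psi_x\|^2\,,\qquad\cE(\psi)=K(\psi)+J\big\langle w(\Lambda)-W_\Lambda\big\rangle_\psi\,.
\]
We write $K(\psi;A)$ for the part of the sum coming from edges in $A$. The form $\cE$ is that of $h_\Lambda+2d+Jw(\Lambda)$, so
\[
e_\Lambda(J)+2d=\min_{\|\psi\|=1}\cE(\psi)\,.
\]
Finally, let $\kappa=\sup_Qw(Q)/\#Q$, where $Q$ runs over the rectangular boxes of $\Zd$. Then $\frac12\leq\kappa\leq d$.

\begin{remark}
By Lemma~\ref{lem:spin}(2) below, $\kappa$ is also the limit of $w(Q)/\#Q$ along large cubes. From now on $R$ is given by \eqref{intro:R}. This means exactly that $\nu_R=\kappa J$. In particular $J$ is of order $R^{-d-2}$.
\end{remark}

\subsection{Properties of the exchange energy and of the total spin}
For $A\subset\Lambda$, let $n_A$ be the number of spins in $A$, and define $S_A\geq0$ by $(\sum_{x\in A}\mathbf S_x)^2=S_A(S_A+1)$. The operator
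\[
G_A=\tfrac12n_A-S_A\geq0
\]
measures the distance of $A$ from saturated ferromagnetism. It commutes with $X$ and with $W_A$.

\begin{lemma}\label{lem:spin}
\begin{itemize}
\item[(1)] If $A,A'$ are disjoint and joined by $b$ edges, then $0\leq w(A\cup A')-w(A)-w(A')\leq b$.
\item[(2)] If each side of the box $Q$ has at least $\ell$ sites, then $(\kappa-d/\ell)\#Q\leq w(Q)\leq\kappa\#Q$.
\item[(3)] On $\cH$ we have $W_A\leq w(A)$ and $W_A\leq2dG_A$.
\item[(4)] If $A\subset A'$, then $G_A$ and $G_{A'}$ commute, and $G_A\leq G_{A'}\leq G_A+\#(A'\setminus A)$.
\item[(5)] $\frac12\#A\,G_A\leq\sum_{a\neq b}\sg_{ab}$, where the sum runs over ordered pairs in $A$.
\end{itemize}
\end{lemma}

\begin{proof}
Statement (1) follows from $0\leq\sg_{xy}\leq1$. For (2), let $Q'$ be any box and let $Q''$ be a box which can be tiled by translates of $Q$ and also by translates of $Q'$. By (1),
\[
w(Q')/\#Q'\leq w(Q'')/\#Q''\leq w(Q)/\#Q+d/\ell\,.
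\]
The first bound in (3) holds because $w(A\setminus\{x\})\leq w(A)$. By rotation invariance it suffices to check the second on highest weight vectors. For these, $G_A$ is the number of down spins in $A$, and $\sg_{xy}$ is at most the number of down spins in $\{x,y\}$.

For (4), note that $G_A$ is invariant under spin rotations, and that adding one spin $\frac12$ changes the total spin by $\pm\frac12$. Finally, expanding the square of the total spin gives $\sum_{a\neq b}\sg_{ab}=G_A(\frac12n_A+S_A+1)$. Since $n_A\geq\#A-1$, this proves (5).
\end{proof}

\subsection{A quantitative Nagaoka theorem}
Nagaoka's theorem says that $K(\psi)=0$ forces $G_\Lambda\psi=0$. We need a local and quantitative version. The proof uses the path comparison method, see \cite{DS}. Let $A^+$ be the set of sites at distance at most $2d$ from the convex hull of $A$.

\begin{proposition}\label{prop:nagaoka}
Let $M$ be large and let $A\subset\Lambda$ have diameter at most $r$, where $1\leq r\leq M/8$. Then for every $f\in\cH$,
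\[
\sum_{x\in A}\langle f_x,G_Af_x\rangle\leq Cr^2\,\#A\;K(f;A^+)\,.
\]
\end{proposition}

\begin{proof}
{\bf Step 1:} {\it A closed path of the hole.} A move exchanges the hole with a neighbouring spin. By Wilson's theorem \cite{Wil}, on a $2$-connected bipartite graph which is not a cycle, closed paths of the hole induce all even permutations of the other vertices. We apply this to the cube $\{-1,0,1\}^d$. It shows that any placement of the hole and of at most two tagged spins in the cube can be turned into any other by at most $C$ moves inside the cube.

Let $x,a,b\in A$ be distinct, put the hole at $x$, and tag the spins at $a$ and $b$. Any two sites are joined by a self-avoiding lattice path within distance $\sqrt d/2$ of the segment between them. Move the hole along such a path from $x$ towards $a$, and stop one step before $a$. The first tagged spin has not moved, and the second is at a site $b'$ with $|b'-b|\leq1$.

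Let $z_0=a,\dots,z_k=b'$ be such a path from $a$ to $b'$, and let $V_j=z_j+\{-1,0,1\}^d$. Suppose that the first tagged spin is at $z_j$ and that the hole is in $V_j$. If $b'\notin V_j$, use moves in $V_j$ to bring that spin to $z_{j+1}$ and the hole to $z_j$. At the first $j$ with $b'\in V_j$, use moves in $V_j$ to bring the hole and both tagged spins to corners of one unit square. Let the hole go once around this square, and then undo all the earlier moves.

The hole is now back at $x$, and the spins have undergone a $3$-cycle $\pi$ on $a$, $b$ and a third site. The path has at most $Cr$ steps, crosses each edge at most $C$ times, and stays within distance $2d$ of $[x,a]\cup[a,b]$.

\noindent{\bf Step 2:} {\it Estimate of one singlet.} The space $(\mathbb C^2)^{\otimes3}$ contains no totally antisymmetric vector. Hence a vector fixed by $\pi$ is symmetric in the three spins, and is annihilated by $\sg_{ab}$. Since $\pi^3=1$, it follows that $(1-\pi)^*(1-\pi)\geq3\sg_{ab}$. Telescoping along the path and using the Cauchy--Schwarz inequality, we get
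\begin{equation}\label{eq:singlet}
3\|\sg_{ab}f_x\|^2\leq\|f_x-\pi f_x\|^2\leq Cr\sum\|f_{v'}-\tau_{vv'}f_v\|^2\,,
\end{equation}
where the sum runs over the edges $v\sim v'$ with endpoints within distance $2d$ of $[x,a]\cup[a,b]$.

\noindent{\bf Step 3:} {\it Counting.} A given site $v$ is within distance $2d$ of $[a,b]$ for at most $Cr\#A$ pairs $(a,b)\in A^2$. Indeed, by symmetry we may assume that $v$ is within distance $2d$ of the half of the segment ending at $b$. Then $b$ is within distance $4d$ of the segment $[v,2v-a]$, which leaves at most $Cr$ choices of $b$ for each $a$.

Thus each edge appears in \eqref{eq:singlet} for at most $Cr(\#A)^2$ triples $(x,a,b)$. We sum over the triples, recall that $\sg_{ab}f_x=0$ for $x\in\{a,b\}$, and apply Lemma~\ref{lem:spin}(5).
\end{proof}

\section{Fluctuation estimates}\label{sec:fluct}

From now on $R$ is large and $M\geq R^2$. We use the scales
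\[
\delta=R^{-\frac2{d+9}}\,,\qquad\ell=\lceil\delta^2R\rceil\,,\qquad L=\delta^{-\frac12}R\,.
\]
They satisfy $\ell\ll R\ll L\ll M$ and $R^{-2}\le\delta^3$. A direct computation, using $d\geq2$ in the third relation, gives
\begin{equation}\label{eq:scales}
L^{-2}=\delta R^{-2}\,,\qquad L^d/\ell\leq\delta R^d\,,\qquad(\delta\ell^d)^{-2}\leq\delta R^{-2}\,,\qquad J^2L^{2d}\leq C\delta R^{-2}\,.
\end{equation}
Fix a partition of $\Lambda$ into boxes whose sides have between $\ell$ and $2\ell$ sites. We call them \emph{blocks}. The operators $X$ and $G_Q$, for all blocks $Q$, commute, so they can be measured simultaneously.

\begin{definition}
A block $Q$ is \emph{polarized} if $G_Q\leq2\delta\#Q$. The \emph{droplet} $\cD$ is the union of the polarized blocks which meet $\BB_{2L}(X)$. On each joint eigenspace of $X$ and $(G_Q)_Q$, the droplet is a fixed union of blocks, whose total spin leaves that eigenspace invariant. This defines operators $\#\cD$, $S_\cD$ and $G_\cD$ on $\cH$.
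\end{definition}

\begin{theorem}\label{thm:main}
For every $d\geq2$ there are $J_0,C>0$ such that the following holds for $0<J\leq J_0$ and all even $M\geq R^2$.
\begin{itemize}
\item[(i)] Energy: $|e_\Lambda(J)+2d-m_R|\leq C\delta R^{-2}$.
\end{itemize}
Let moreover $\alpha\in[0,1]$, and let $\psi\in\cH$ be a unit vector with $\cE(\psi)\leq e_\Lambda(J)+2d+\alpha R^{-2}$.
\begin{itemize}
\item[(ii)] Shape: $\langle\one_{\{X\notin\cD\}}\rangle_\psi\leq C\delta^3$, and
\[
\Big\langle\min_{z\in\Lambda}\#\big(\cD\Delta\BB_R(z)\big)\Big\rangle_\psi\leq CR^d(\alpha+\delta)^{\frac12}\,.
\]
\item[(iii)] Spin:
\[
\Big\langle\big|S_\cD-\tfrac12\omega R^d\big|\Big\rangle_\psi\leq CR^d(\alpha+\delta)^{\frac1{24d^2}}\,.
\]
\end{itemize}
\end{theorem}

\begin{remark}
A ground state can be chosen with definite momentum, and then the polaron has no definite position. This is why the minimum over $z$ is taken inside the expectation. The proof uses no information on the antiferromagnet beyond Lemma~\ref{lem:spin}. In particular it does not require N\'eel order.
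\end{remark}

We first bound the exchange energy from below by the volume of the droplet.

\begin{lemma}\label{lem:volume}
On $\cH$ we have $w(\Lambda)-W_\Lambda\geq(\kappa-C\delta)\#\cD-C\delta R^d$.
\end{lemma}

\begin{proof}
We work on $\cH_x$. Let $Q$ run over the blocks meeting $\BB_{2L}(x)$, and let $O$ be the complement of their union. At most $CL^d/\ell$ edges leave these blocks. By Lemma~\ref{lem:spin}(1) and $W_O\leq w(O)$,
\[
w(\Lambda)-W_\Lambda\geq\sum_Q\big(w(Q)-W_Q\big)-CL^d/\ell\,.
\]
Since $W_Q$ commutes with $G_Q$, Lemma~\ref{lem:spin}(2),(3) give
\[
w(Q)-W_Q\geq(\kappa-d/\ell-4d\delta)\,\#Q\,\one_{\{G_Q\leq2\delta\#Q\}}\,.
\]
The claim follows from \eqref{eq:scales}, which also implies $1/\ell\leq\delta$.
\end{proof}

The next lemma replaces the droplet by a fixed set. It is a version of the IMS localization formula \cite{CFKS}, applied to the block spins as well as to the position. A localization in particle number is used in a similar way in \cite{LS}.

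\begin{lemma}\label{lem:IMS}
There are finitely many real functions $\chi_i$ of $X$ and $(G_Q)_Q$ with $\sum_i\chi_i^2=1$, and unions of blocks $Z_i$, with the following properties.
\begin{itemize}
\item[(1)] $\sum_iK(\chi_i\psi)\leq K(\psi)+C\delta R^{-2}\|\psi\|^2$ for all $\psi\in\cH$.
\item[(2)] On the range of $\chi_i$, the hole lies in a fixed ball of radius $L$, and $Z_i\subset\cD$.
\item[(3)] Every $\varphi$ in the range of $\chi_i$ satisfies $\sum_{x\notin Z_i}\|\varphi_x\|^2\leq C\delta^3R^2K(\varphi)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:mu} there is $\zeta\geq0$ supported in $\BB_L$ with $\sum\zeta^2=1$ and $D(\zeta)\leq CL^{-2}$. For each block, let $\theta_Q(g)$ equal $0$ for $g\leq\delta\#Q$, equal $\pi/2$ for $g\geq2\delta\#Q$, and be affine in between. For $y\in\Lambda$ let $\mathcal Q_y$ be the family of blocks meeting $\BB_L(y)$. An index is a pair $i=(y,Z)$, where $Z$ is the union of a subfamily of $\mathcal Q_y$. We set $Z_i=Z$ and
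\[
\chi_i=\zeta(X-y)\prod_{Q\subset Z}\cos\theta_Q(G_Q)\prod_{Q\in\mathcal Q_y,\ Q\not\subset Z}\sin\theta_Q(G_Q)\,.
\]
Summing first over $Z$ and then over $y$ gives $\sum_i\chi_i^2=1$.

On the range of $\chi_i$ we have $X\in\BB_L(y)$, hence $\BB_L(y)\subset\BB_{2L}(X)$, and all blocks of $Z$ are polarized. This proves (2). The other blocks of $\mathcal Q_y$ satisfy $G_Q\geq\delta\#Q$ on this range. For each of them, Proposition~\ref{prop:nagaoka} gives
\[
\delta\sum_{x\in Q}\|\varphi_x\|^2\leq C\ell^2K(\varphi;Q^+)\,.
\]
The sets $Q^+$ have bounded overlap and $\ell^2/\delta\leq C\delta^3R^2$, so (3) follows.

For (1), let $\psi_{x,g}$ be the component of $\psi$ with $X=x$ and $(G_Q)_Q=g$. Expanding the squares, we find
\begin{equation}\label{eq:IMS}
\sum_iK(\chi_i\psi)-K(\psi)=\sum\Big(1-\sum_i\chi_i(x,g)\chi_i(x',g')\Big)\langle\psi_{x',g'},\tau_{xx'}\psi_{x,g}\rangle\,,
\end{equation}
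where the outer sum runs over ordered pairs of neighbours $x,x'$ and over $g,g'$. The operator $\tau_{xx'}$ commutes with $G_{Q\setminus\{x,x'\}}$. By Lemma~\ref{lem:spin}(4), the scalar product therefore vanishes unless $g_Q=g'_Q$ for the blocks containing neither $x$ nor $x'$, and $|g_Q-g'_Q|\leq2$ for the others. So each $(x,g)$ is coupled to at most $C$ pairs $(x',g')$. For these,
\[
1\geq\sum_i\chi_i(x,g)\chi_i(x',g')=\sum_y\zeta(x-y)\zeta(x'-y)\prod_{Q\in\mathcal Q_y}\cos\big(\theta_Q(g_Q)-\theta_Q(g'_Q)\big)\geq1-\frac C{L^2}-\frac C{(\delta\ell^d)^2}\,.
\]
Now (1) follows from \eqref{eq:IMS}, \eqref{eq:scales} and the Cauchy--Schwarz inequality.
\end{proof}

Lemma~\ref{lem:volume} leads us to the quadratic form
\[
\cI(\varphi)=K(\varphi)+\nu_R\langle\#\cD\rangle_\varphi\,,
\]
which we now study on localized states.

\begin{lemma}\label{lem:local}
There are $C_1,\eta_0>0$, depending only on $d$, such that every unit vector $\varphi$ in the range of some $\chi_i$ satisfies $\cI(\varphi)\geq m_R-C_1\delta R^{-2}$. If in addition $\cI(\varphi)\leq m_R+\eta R^{-2}$ with $\delta\leq\eta\leq\eta_0$, then for some $z\in\Lambda$
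\begin{equation}\label{eq:local}
\big\langle\#(\cD\Delta\BB_R(z))\big\rangle_\varphi\leq C\eta^{\frac12}R^d\,,\qquad\langle G_\cD\rangle_\varphi\leq C\eta^{\frac1{24d^2}}R^d\,.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1:} {\it Energy and shape.} We may assume that $\cI(\varphi)\leq2m_R$. Put $Z=Z_i$ and $u(x)=\|\varphi_x\|$. By Lemma~\ref{lem:IMS}(2) we may work in $\Zd$. Since $\tau_{xy}$ is unitary, $D(u)\leq K(\varphi)$, and so
\[
\cI(\varphi)\geq D(u)+\nu_R\#Z+\nu_R\langle\#(\cD\setminus Z)\rangle_\varphi\,.
\]
By Lemma~\ref{lem:IMS}(3), Lemma~\ref{lem:FK} applies to $u$ and $Z$. This proves the lower bound on $\cI(\varphi)$. Under the additional assumption it also gives a point $z$, which we take to be $0$, such that
\begin{equation}\label{eq:step1}
\langle\#(\cD\setminus Z)\rangle_\varphi\leq C\eta R^d\,,\qquad\#(Z\Delta\BB_R)\leq C\eta^{\frac12}R^d\,.
\end{equation}
The first estimate in \eqref{eq:local} follows. We also obtain
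\begin{equation}\label{eq:kinetic}
K(\varphi)\leq m_R+\eta R^{-2}-\nu_R\#Z\leq(\lambda+C\eta^{\frac12})R^{-2}\,.
\end{equation}

\noindent{\bf Step 2:} {\it Cut-off.} The Sobolev inequality for functions of bounded variation, applied to $\bar u^2$, gives
\[
\|u^2\|_{\ell^{d/(d-1)}}\leq C\sum_{x\sim y}|u(x)^2-u(y)^2|\leq CD(u)^{\frac12}\leq CR^{-1}\,.
\]
By H\"older's inequality, Lemma~\ref{lem:IMS}(3) and \eqref{eq:step1}, for $0\leq\varepsilon<1$ we have
\begin{equation}\label{eq:tail}
\sum_{x\notin\BB_{(1-\varepsilon)R}}u(x)^2\leq C\delta^3+CR^{-1}\big(\#(Z\setminus\BB_{(1-\varepsilon)R})\big)^{\frac1d}\leq C(\varepsilon+\eta^{\frac12})^{\frac1d}\,.
\end{equation}
Set $\rho=\eta^{1/(8d)}$ and note that $\rho R$ is large. By \eqref{eq:tail}, the sum of $u^2$ outside $\BB_R$ is at most $C\rho^4$. Let $\xi$ be the radial function which equals $1$ on $B_R$, vanishes outside $B_{(1+\rho)R}$, and is affine in $|x|$ in between. We have
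\[
\|\xi(y)\varphi_y-\xi(x)\tau_{xy}\varphi_x\|\leq\|\varphi_y-\tau_{xy}\varphi_x\|+|\xi(x)-\xi(y)|\,u(x)\,,
\]
and when $\xi(x)\neq\xi(y)$ we can label the edge so that $x\notin\BB_R$. Hence $K(\xi\varphi)^{1/2}\leq K(\varphi)^{1/2}+C\rho R^{-1}$. Together with \eqref{eq:kinetic} this gives
\begin{equation}\label{eq:cutoff}
K(\xi\varphi)\leq(\lambda+C\rho)R^{-2}\,,\qquad\|\xi\varphi\|^2\geq1-C\rho^4\,.
\end{equation}

\noindent{\bf Step 3:} {\it Removing the confinement energy.} Let $\phi$ be the first Dirichlet eigenfunction of $B_{(1+2\rho)R}$, normalized by $\phi(0)=1$. Then $\phi\leq1$ and $\phi(x)\geq c(1+2\rho-|x|/R)$ in this ball. By Taylor's formula, for $x\in\BB_{(1+\rho)R}$,
\begin{equation}\label{eq:super}
\sum_{y\colon y\sim x}\big(\phi(x)-\phi(y)\big)\geq\frac{\lambda\,\phi(x)}{(1+2\rho)^2R^2}-\frac C{R^4}\geq\frac{\lambda-C\rho}{R^2}\,\phi(x)\,.
\end{equation}
Define $f_x=\xi(x)\varphi_x/\phi(x)$ for $x\in\BB_{(1+\rho)R}$, and $f_x=0$ otherwise. On each edge meeting $\BB_{(1+\rho)R}$,
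\begin{multline*}
\|\phi(y)f_y-\phi(x)\tau_{xy}f_x\|^2=\phi(x)\phi(y)\|f_y-\tau_{xy}f_x\|^2\\
+\big(\phi(x)-\phi(y)\big)\big(\phi(x)\|f_x\|^2-\phi(y)\|f_y\|^2\big)\,.
\end{multline*}
Summing over these edges and using \eqref{eq:super} and \eqref{eq:cutoff}, we obtain
\begin{equation}\label{eq:excess}
\sum\phi(x)\phi(y)\|f_y-\tau_{xy}f_x\|^2\leq K(\xi\varphi)-\frac{\lambda-C\rho}{R^2}\|\xi\varphi\|^2\leq C\rho R^{-2}\,.
\end{equation}

\noindent{\bf Step 4:} {\it Total spin.} Let $\varepsilon=\rho^{1/3}$ and $A=\BB_{(1-\varepsilon)R}$. On $A^+$ we have $\phi\geq c\varepsilon$, so \eqref{eq:excess} gives $K(f;A^+)\leq C\varepsilon R^{-2}$. For $x\in A$ we have $\varphi_x=\phi(x)f_x$. Proposition~\ref{prop:nagaoka} therefore yields
\[
\sum_{x\in A}\langle\varphi_x,G_A\varphi_x\rangle\leq C\varepsilon R^d\,.
\]
For $x\notin A$ we use $G_A\leq\#A$ and \eqref{eq:tail}. Altogether $\langle G_A\rangle_\varphi\leq C\varepsilon^{1/d}R^d$. Now apply Lemma~\ref{lem:spin}(4) to the inclusions $Z\subset\cD$, $Z\cap A\subset Z$ and $Z\cap A\subset A$. With \eqref{eq:step1} this gives
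\[
\langle G_\cD\rangle_\varphi\leq\langle G_A\rangle_\varphi+\#(Z\setminus A)+\langle\#(\cD\setminus Z)\rangle_\varphi\leq C\varepsilon^{\frac1d}R^d\,.
\]
Since $\varepsilon^{1/d}=\eta^{1/(24d^2)}$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\bf Step 1:} {\it Upper bound.} Covering a ball with blocks and using Lemma~\ref{lem:spin}(1),(2), we find for $r\leq2R$
\begin{equation}\label{eq:wball}
w(\BB_r)\leq\kappa\omega r^d+C\ell R^{d-1}+CR^d/\ell\leq\kappa\omega r^d+C\delta R^d\,.
\end{equation}
We use the customary trial state. Let $A=\BB_R$, and let $u$ be a normalized eigenfunction for $\mu_1(A)$. Let $\psi_x$ be $u(x)$ times the state with the hole at $x$, all other spins of $A$ up, and a fixed top eigenvector of $W_{\Lambda\setminus A}$ outside $A$. Then $K(\psi)=\mu_1(A)$ and $\langle W_\Lambda\rangle_\psi\geq w(\Lambda\setminus A)$. By Lemma~\ref{lem:spin}(1), \eqref{eq:mu} and \eqref{eq:wball},
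\[
\cE(\psi)\leq\mu_1(A)+Jw(A)+CJR^{d-1}\leq m_R+C\delta R^{-2}\,.
\]

\noindent{\bf Step 2:} {\it Lower bound.} Let $\psi$ be any unit vector. Put $p_i=\|\chi_i\psi\|^2$ and, when $p_i>0$, $\varphi_i=p_i^{-1/2}\chi_i\psi$. Then $\sum_ip_i=1$, and
\begin{equation}\label{eq:mixture}
\langle O\rangle_\psi=\sum_ip_i\langle O\rangle_{\varphi_i}
\end{equation}
for every $O$ which commutes with $X$ and with all $G_Q$. Lemma~\ref{lem:volume} and Lemma~\ref{lem:IMS}(1) give
\begin{equation}\label{eq:chain}
\cE(\psi)\geq(1-C\delta)\,\cI(\psi)-C\delta R^{-2}\geq(1-C\delta)\sum_ip_i\,\cI(\varphi_i)-C\delta R^{-2}\,.
\end{equation}
By Lemma~\ref{lem:local}, the right-hand side is at least $m_R-C\delta R^{-2}$. This proves (i).

\noindent{\bf Step 3:} {\it Fluctuations.} Let $\psi$ be as in the statement, and set
\[
\eta_i=R^2\big(\cI(\varphi_i)-m_R\big)+(C_1+1)\delta\geq\delta\,.
\]
By (i) and \eqref{eq:chain}, $\sum_ip_i\eta_i\leq C(\alpha+\delta)$. In particular $\sum_ip_iK(\varphi_i)\leq CR^{-2}$. The first claim of (ii) then follows from \eqref{eq:mixture} and Lemma~\ref{lem:IMS}(2),(3).

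Write $\mathcal A=\min_z\#(\cD\Delta\BB_R(z))$. Both $\mathcal A$ and $G_\cD$ are at most $\#\cD+CR^d$. If $\eta_i>\eta_0$, their expectations in $\varphi_i$ are therefore at most $C\eta_iR^d$. If $\eta_i\leq\eta_0$, we use \eqref{eq:local}. In both cases
\[
\langle\mathcal A\rangle_{\varphi_i}\leq CR^d\big(\eta_i^{\frac12}+\eta_i\big)\,,\qquad\langle G_\cD\rangle_{\varphi_i}\leq CR^d\big(\eta_i^{\frac1{24d^2}}+\eta_i\big)\,.
\]
We average with \eqref{eq:mixture} and use Jensen's inequality. This proves (ii). It also proves (iii), because $|S_\cD-\frac12\omega R^d|\leq G_\cD+\mathcal A+CR^{d-1}$.
\end{proof}

\section{Loop expansion and the Hubbard model}\label{sec:hubbard}

For $A\subset\Lambda$ let $\mathcal F_A$ be the Fock space of electrons on $A$. Let $q_x=1-n_x\in\{-1,0,1\}$ be the charge at $x$, and set
\[
T_{x\to y}=-\sum_\sigma c^*_{x\sigma}c_{y\sigma}\,,\qquad T_{xy}=T_{x\to y}+T_{y\to x}\,,\qquad H_A=\sum_{x\sim y,\ x,y\in A}T_{xy}+\frac U2\sum_{x\in A}q_x^2\,.
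\]
The operator $T_{x\to y}$ moves one unit of charge from $x$ to $y$ and has norm at most $2$. The Hamiltonian $H_A$ differs from the one with interaction $U\sum_xn_{x\uparrow}n_{x\downarrow}$ by an affine function of the particle number, which cancels in second differences of the energy.

Let $E_k(A)$ be the lowest eigenvalue of $H_A$ at total charge $k$, and let $E(A)=\min_kE_k(A)$. The particle-hole transformation $c_{x\sigma}\mapsto(-1)^{x_1+\dots+x_d}c^*_{x\sigma}$ preserves each $H_A$ and reverses all charges. Hence $E_k=E_{-k}$. Throughout this section $J=4/U$, and $R,\delta,L$ are defined from $J$ as before.

\begin{theorem}\label{thm:hubbard}
For every $d\geq2$ there are $U_0,C>0$ such that the following holds for $U\geq U_0$ and all even $M\geq R^2$.
\begin{itemize}
\item[(i)] One hole:
\[
\Big|E_{1}(\Lambda)-E_0(\Lambda)-\Big(\frac U2-2d+m_R\Big)\Big|\leq C\delta R^{-2}\,.
\]
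\item[(ii)] Two holes: if $d\in\{2,3\}$, then $2E_1(\Lambda)-E_0(\Lambda)-E_2(\Lambda)\geq m_R/25$.
\end{itemize}
\end{theorem}

The usual perturbative derivation of the $t$-$J$ model is not uniform in $M$. In a large torus the ground state contains many empty and doubly occupied sites, and none of them is singled out as the doped hole. We first study a model in which one hole is marked, and then compare it with the Hubbard model.

\subsection{A marked hole}
Product states show that $E(A\cup A')\leq E(A)+E(A')$ for disjoint sets, and that $E(A)\leq0$. In particular $E(A)$ is nonincreasing in $A$.

The operator $\sum_{y\colon y\sim x}T_{xy}$, restricted to $y\in A$, has norm at most $C$ and exchanges the two eigenspaces of the projection $q_x^2$. By the Cauchy--Schwarz inequality it is bounded below by $-\frac U2q_x^2-C/U$. Hence
\begin{equation}\label{eq:remove}
H_A\geq H_{A\setminus\{x\}}-C/U\,.
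\end{equation}
Let $A=\BB_r$ with $1\le r\leq L$. Removing from $\Lambda$, one at a time, the sites outside $A$ which have a neighbour in $A$, we obtain
\begin{equation}\label{eq:split}
E(A)+E(\Lambda\setminus A)-Cr^{d-1}/U\leq E(\Lambda)\leq E(A)+E(\Lambda\setminus A)\,.
\end{equation}

For general $A$, let $\widetilde\cH_A$ be the space of families $f=(f_x)_{x\in A}$ with $f_x\in\mathcal F_A$ and $q_xf_x=f_x$, with norm given by $\|f\|^2=\sum_x\|f_x\|^2$. Define a self-adjoint operator on it by
\[
(\widetilde H_Af)_y=H_{A\setminus\{y\}}f_y+\sum_{x\in A\colon x\sim y}\one_{\{q_y=1\}}T_{xy}f_x\,,
\]
and let $\widetilde E(A)$ be its lowest eigenvalue. The marked hole can exchange places with a singly occupied site, but cannot be annihilated.

\begin{lemma}\label{lem:schur}
For every nonempty $A\subset\BB_L$,
\[
|E(A)+Jw(A)|\leq C\delta R^{-2}\,,\qquad|\widetilde E(A)-\min\spec h_A|\leq C\delta R^{-2}\,.
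\]
\end{lemma}

\begin{proof}
Write $H_A$, or $\widetilde H_A$, as $V+T$. Here $V=\frac U2\sum q_x^2$, with the sum over unmarked sites, and $T$ contains the hopping terms. Then $\|T\|\leq CL^d\leq U/8$, and the lowest eigenvalue $e$ satisfies $|e|\leq\|T\|$.

Let $P$ project onto the kernel of $V$, and put $Y=P^\perp TP$. The operator $Y$ creates two opposite charges on an edge with unmarked endpoints. Different edges give orthogonal states, and $PT_{xy}^2P=4\sg_{xy}$ on such an edge. Therefore $VY=UY$ and $Y^*Y=4W_A$.

On the range of $P^\perp$ we have $V\geq U/2$ and $V+P^\perp TP^\perp-e\geq U/4$. By the Schur complement formula, $e$ is the lowest eigenvalue of
\[
PTP-Y^*\big(V+P^\perp TP^\perp-e\big)^{-1}Y\,.
\]
By the resolvent identity and \eqref{eq:scales}, this operator differs in norm from $PTP-JW_A$ by at most $C\|T\|\|Y\|^2U^{-2}\leq CJ^2L^{2d}\leq C\delta R^{-2}$. For $H_A$ we have $PTP=0$. For $\widetilde H_A$ we have $PTP-JW_A=h_A$.
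\end{proof}

\begin{lemma}\label{lem:marked}
We have $\widetilde E(\Lambda)\geq E(\Lambda)-2d+m_R-C\delta R^{-2}$.
\end{lemma}

\begin{proof}
Localize the marked hole with the functions $\zeta(\cdot-y)$ from the proof of Lemma~\ref{lem:IMS}. As in \eqref{eq:IMS}, the error is at most $CL^{-2}$. By translation invariance there is a unit vector $f$, with $f_x=0$ outside $A=\BB_L$, whose energy is at most $\widetilde E(\Lambda)+CL^{-2}$. In each $H_{\Lambda\setminus\{x\}}$, use \eqref{eq:remove} to remove the sites outside $A$ which have a neighbour in $A$. This gives
\[
\widetilde E(\Lambda)+CL^{-2}\geq\widetilde E(A)+E(\Lambda\setminus A)-CL^{d-1}/U\,.
\]
By \eqref{eq:split}, \eqref{eq:scales} and Lemma~\ref{lem:schur},
\[
\widetilde E(\Lambda)-E(\Lambda)\geq\min\spec h_A+Jw(A)-C\delta R^{-2}\,.
\]
Now test $h_\Lambda$ with the product of a ground state of $h_A$ and a top eigenvector of $W_{\Lambda\setminus A}$. By Lemma~\ref{lem:spin}(1),
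\[
e_\Lambda(J)\leq\min\spec h_A+Jw(A)+CJL^{d-1}\,.
\]
The claim follows from Theorem~\ref{thm:main}(i).
\end{proof}

\subsection{The loop expansion}
The description of charges by winding space-time loops is used for lattice bosons in \cite{ALSSY}, where the weights are positive. Here they are not. We therefore fix a single loop, sum over everything else exactly, and estimate the result in operator norm.

\begin{proposition}\label{prop:loops}
If $U$ is large enough, depending only on $d$, then
\begin{itemize}
\item[(1)] $E(A)=E_0(A)$ for every $A\subset\Lambda$;
\item[(2)] $E_1(\Lambda)\geq\frac U2+\min\{\widetilde E(\Lambda),E(\Lambda)\}-C/U$.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf Step 1:} {\it Loops.} Let $\Pi_k$ project onto total charge $k$. Expand $\Tr(\Pi_ke^{-\beta H_A})$ as a Dyson series in the operators $T_{x\to y}$, and insert the projections onto charge configurations. The series converges absolutely. Its terms are indexed by periodic histories of the charges on $A\times(\mathbb R/\beta\Z)$, with finitely many jumps at distinct times.

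Draw a vertical line oriented forward in time where $q_x=1$, and one oriented backward in time where $q_x=-1$. For each jump $T_{x\to y}$ draw an arrow from $x$ to $y$. At such a jump, $q_x$ changes from $1$ to $0$ or from $0$ to $-1$. So exactly one vertical line touches the tail of the arrow, and it points towards the tail. Likewise, exactly one vertical line touches the head, and it points away. Thus a history is a family of disjoint oriented simple loops. The winding numbers $k(\gamma)$ of its loops in the time direction add up to $k$.

For a loop $\gamma$, let $\gamma(t)$ be the set of sites it occupies at time $t$, let $|\gamma|=\int_0^\beta\#\gamma(t)\,dt$, and let $p(\gamma)$ be its number of jumps. Multiply the weight of each history by $k=\sum_\gamma k(\gamma)$, and sum first over the histories containing a given loop. Between two consecutive jump times of $\gamma$, the other jumps are arbitrary jumps in $A\setminus\gamma(t)$. Hence
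\begin{equation}\label{eq:oneloop}
k\Tr(\Pi_ke^{-\beta H_A})=\int k(\gamma)\Tr(\Pi_k\,\mathcal U_\gamma)\,d\gamma\,.
\end{equation}
Here $d\gamma$ is counting measure in the discrete data and Lebesgue measure in the jump times. The operator $\mathcal U_\gamma$ is a time-ordered product. It has a factor $-T_{x\to y}$ for each jump of $\gamma$. For each intermediate time interval, of length $s$, it has the factor
\[
\exp\Big(-s\Big(\frac U2\#\gamma(t)+H_{A\setminus\gamma(t)}\Big)\Big)
\]
multiplied by the projection onto the charges prescribed on $\gamma(t)$. Since $H_{A\setminus\gamma(t)}\geq E(A)$,
\begin{equation}\label{eq:norm}
\|\mathcal U_\gamma\|\leq2^{p(\gamma)}e^{-\frac U2|\gamma|-\beta E(A)}\,.
\end{equation}

\noindent{\bf Step 2:} {\it Long loops.} A loop with $k(\gamma)\neq0$ occupies some site at time $0$. Start there and follow the orientation. The loop is determined by the starting site, the initial time direction, and the following data for each jump: the vertical distance travelled since the previous jump (or since the start), the direction of the jump, and the next time direction. The change of variables from the distances to the jump times has Jacobian $\pm1$. The distances add up to at most $|\gamma|$. Therefore
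\[
\int_{\{k(\gamma)\neq0\}}2^{p(\gamma)}e^{-16d|\gamma|}\,d\gamma\leq2\#A\sum_{p\geq0}\Big(\frac{8d}{16d}\Big)^p=4\#A\,.
\]
Let $U\geq64d$, and note that $|k(\gamma)|\leq\#A$. By \eqref{eq:norm}, any set of loops with $|\gamma|\geq j\beta$ contributes to \eqref{eq:oneloop} at most
\begin{equation}\label{eq:long}
C_A\exp\big(-\beta E(A)-j\beta(U/2-16d)\big)
\end{equation}
in absolute value, where $C_A$ does not depend on $\beta$. Every loop satisfies $|\gamma|\geq|k(\gamma)|\beta$. Taking $j=1$ and letting $\beta\to\infty$, we get $E_k(A)>E(A)$ for $k\neq0$. This proves (1).

\noindent{\bf Step 3:} {\it Knots.} Now let $A=\Lambda$, $k=1$ and $E_*=\min\{\widetilde E(\Lambda),E(\Lambda)\}$. Call a time $t$, other than a jump time, \emph{simple} if $\#\gamma(t)=1$. Let $\mathcal C_\pm$ be the set of loops with $k(\gamma)=\pm1$ which have a simple time. All other loops with $k(\gamma)\neq0$ satisfy $|\gamma|\geq2\beta$. By \eqref{eq:long}, they contribute at most $C_\Lambda e^{-\beta(U/2+E_*)}$.

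Let $\gamma\in\mathcal C_+$. Then $\#\gamma(t)$ is odd. A \emph{knot} is the part of $\gamma$ in a maximal time arc on which $\#\gamma(t)\geq3$, including the jumps at both ends. Cutting $\gamma$ at simple times just before and just after this arc splits it into two paths, one on each side of the cuts. So a knot is a single oriented path.

A \emph{shape} $\kn$ is a knot modulo translations in space and time. If it has duration $t(\kn)$, vertical length $|\kn|$ and $p(\kn)$ jumps, then $|\kn|\geq3t(\kn)$ and $p(\kn)\geq2$. A shape with $p$ jumps is determined by at most $4d$ choices at each jump and by the $p-1$ vertical distances between successive jumps along the path. The change of variables from the $p$ jump times to the earliest jump time and these distances has Jacobian $\pm1$. With the corresponding measure $d\kn$ on shapes,
\begin{equation}\label{eq:Theta}
\Theta:=\int2^{p(\kn)}e^{-\frac U2(|\kn|-t(\kn))}\,d\kn\leq\int2^{p(\kn)}e^{-\frac U3|\kn|}\,d\kn\leq\sum_{p\geq2}(8d)^p\Big(\frac3U\Big)^{p-1}\leq\frac CU\,.
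\end{equation}

\noindent{\bf Step 4:} {\it Resummation.} Fix the number $r\geq0$ of knots, their shapes and their starting times, with disjoint time arcs. We sum over everything else in $\gamma\in\mathcal C_+$.

Between knots, $\gamma$ is an arbitrary path of one hole running forward in time. The sum over such paths of duration $s$ is the Dyson series of $e^{-s(U/2+\widetilde H_\Lambda)}$ in the hopping of the marked hole. This operator has norm at most $e^{-s(U/2+E_*)}$.

A shape $\kn$ also defines an operator on $\widetilde\cH_\Lambda$. It maps the component $x$ to the component $x+v$, where $v$ is the displacement of the shape, by the corresponding part of the product $\mathcal U_\gamma$. As in \eqref{eq:norm}, its norm is at most $2^{p(\kn)}e^{-U|\kn|/2-t(\kn)E_*}$.

By cyclicity of the trace, our sum is the trace over $\widetilde\cH_\Lambda$ of $\Pi_1$ times an alternating product of these two kinds of operators. Integrating over the shapes and the ordered starting times, we find that $\mathcal C_+$ contributes at most
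\[
\dim\widetilde\cH_\Lambda\;e^{-\beta(U/2+E_*)}\sum_{r\geq0}\frac{(\beta\Theta)^r}{r!}=C_\Lambda e^{-\beta(U/2+E_*-\Theta)}\,.
\]
The same bound holds with $\Pi_{-1}$ in place of $\Pi_1$. By particle-hole symmetry it therefore also bounds the contribution of $\mathcal C_-$. Thus $e^{-\beta E_1(\Lambda)}\leq C_\Lambda e^{-\beta(U/2+E_*-\Theta)}$. Letting $\beta\to\infty$ and using \eqref{eq:Theta} proves (2).
\end{proof}

\subsection{The energies of one and two holes}

\begin{proof}[Proof of Theorem~\ref{thm:hubbard}]
Since $m_R<2d$ for large $R$, the lower bound on $E_1(\Lambda)-E_0(\Lambda)$ in (i) follows from Proposition~\ref{prop:loops} and Lemma~\ref{lem:marked}.

For the upper bounds let $k\in\{1,2\}$, $R\leq r\leq2R$ and $A=\BB_r$. Put $\#A-k$ electrons with spin up in $A$. Their interaction energy is $kU/2$. The one-particle hopping matrix of $A$ has trace zero and, since $A$ is bipartite, its largest eigenvalues are $2d-\mu_j(A)$. Leave the top $k$ levels empty, and take a ground state of charge zero in $\Lambda\setminus A$. The hopping between the two regions has zero expectation, so
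\[
E_k(\Lambda)\leq E_0(\Lambda\setminus A)+k\Big(\frac U2-2d\Big)+\sum_{j\leq k}\mu_j(A)\,.
\]
By Proposition~\ref{prop:loops}(1), \eqref{eq:split}, Lemma~\ref{lem:schur} and \eqref{eq:wball},
\[
E_0(\Lambda\setminus A)\leq E_0(\Lambda)+\nu_R\,\omega r^d+C\delta R^{-2}\,.
\]
Let $a_k=\sum_{j\leq k}\lambda_j(B_1)/\lambda$. We use \eqref{eq:mu} and choose $r=a_k^{1/(d+2)}R$, which lies in $[R,2R]$ in the cases below. This gives
\begin{equation}\label{eq:kholes}
E_k(\Lambda)-E_0(\Lambda)\leq k\Big(\frac U2-2d\Big)+a_k^{\frac d{d+2}}m_R+C\delta R^{-2}\,.
\end{equation}
Since $a_1=1$, this completes the proof of (i).

The first two Dirichlet eigenvalues of the unit ball are squares of zeros of Bessel functions. These zeros are $2.4048\ldots$ and $3.8317\ldots$ for $d=2$, and $\pi$ and $4.4934\ldots$ for $d=3$. Hence $a_2<3.54$ for $d=2$ and $a_2<3.05$ for $d=3$. In both cases $a_2^{d/(d+2)}<1.955$. Combining \eqref{eq:kholes} for $k=2$ with the lower bound in (i), we obtain
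\[
2E_1(\Lambda)-E_0(\Lambda)-E_2(\Lambda)\geq0.045\,m_R-C\delta R^{-2}\,.
\]
For large $U$ this proves (ii).
\end{proof}

\end{document}
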